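\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
{\theorembodyfont{\rmfamily}\newtheorem{definition}[equation]{Definition}}
\newenvironment{pf}{\noindent\textbf{Proof.}}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\O{\mathcal{O}}
\def\Br{\operatorname{Br}}
\def\Gal{\operatorname{Gal}}
\def\cores{\operatorname{cores}}

\begin{document}

\title{Conic Bundles and Degrees of Unirationality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the least degree of a dominant rational map from $\P^3$ to a unirational complex threefold is unbounded, and that it takes every even value. We also study standard conic bundles over $\P^2$ with very general discriminant of degree $n$. Any rational multisection has degree at least $2^{\lfloor n/16\rfloor-1}$, and any unirational parametrization has degree at least $\frac13\lfloor n/16\rfloor$. Of the even degrees of multisections, only two had been excluded before. The proofs use even Clifford algebras, the Hodge index theorem and a non-archimedean islands lemma.
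\end{abstract}

\section{Introduction}

Throughout, fields have characteristic zero and $k$ denotes an algebraically closed field. Varieties are complex unless another ground field is named. We call a plane curve very general if the ratios of its coefficients are algebraically independent over $\Q$.

It is an old problem whether rationally connected varieties are unirational, and conic bundles $X\to\P^2$ are a basic test case. The rationality of conic bundles is now well understood, see \cite{Pro} and the recent preprint \cite{CKPZ}. Much less is known about unirationality. By a criterion of Enriques, $X$ is unirational exactly when it has a rational multisection, that is, a rational surface in $X$ which dominates the base. One exists if the discriminant has degree $n\leq 8$ \cite{Mel,KM}. Iskovskikh conjectured that there is none when $n$ is large and the discriminant is sufficiently general, see \cite[\S1]{DJR}.

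To make the problem quantitative, define the {\it degree of unirationality} of a threefold $X$ to be the least degree of a dominant rational map $\P^3\dashrightarrow X$, or $\infty$ if there is no such map. We consider three questions. Can rational multisections of any given degree be excluded by taking $n$ large? Can the same be done for unirational parametrizations? Is the degree of unirationality bounded on the threefolds where it is finite? The second question is not a formal consequence of the first. A rational multisection gives a parametrization of the same degree, but the converse construction gives no control of the degree.

The closest earlier work is that of Diller, Ji and Riedl \cite{DJR}. Multisections of odd degree are ruled out by Springer's theorem, and they exclude rational multisections of degree two for a very general discriminant with $n\geq 18$. They use the classification of rational double planes, and they leave open the higher degrees as well as parametrizations of degree two. For various other varieties, Pukhlikov excludes parametrizations which are abelian Galois covers, see \cite{Puk} and the references in \cite{DJR}. Schreieder \cite{Sch} obtains large lower bounds for hypersurfaces from the torsion order, but these grow only with the dimension. The torsion order of a conic bundle over $\P^2$ divides two.

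We answer all three questions. Let $X\to\P^2$ be a standard conic bundle with very general discriminant of degree $n$ and put $\rho=\lfloor n/16\rfloor$. In theorem~\ref{tgeneral} we show that {\it every ruled multisection of $X$ has degree at least $2^{\rho-1}$, and every dominant rational map $\P^3\dashrightarrow X$ has degree at least $\rho/3$}. Ruled multisections of degree at most $2^n$ always exist, so exponential growth is the correct rate for them. In theorem~\ref{teven} we show that {\it every even positive integer is the degree of unirationality of a smooth projective threefold}.

We do not prove Iskovskikh's conjecture itself, since our bounds are finite for each $n$. For the same reason our results are independent of the preprint \cite{Mag}, which claims that all rationally connected varieties in characteristic zero are unirational and which we have not verified. For multisections of degree two, the threshold $18$ of \cite{DJR} is better than our $48$.

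Our starting point is the dictionary of Chan and Ingalls \cite{CI} between conic bundles, quaternion orders and quadratic forms. In particular we use their method, based on Catanese's symmetric resolutions \cite{Cat}, of realizing given ramification data by an even Clifford algebra. They apply it to discriminants of degree at most five. In high degree it shows that the Brauer class of $X$ comes from a symmetric matrix with unconstrained entries, which we are free to degenerate. We do this while degenerating the plane to $Y\times\P^1$ with $Y$ an elliptic curve. There every rational curve is a fibre, so we are left with a question about rational functions of one variable.

The paper is arranged as follows. In \S\ref{sconic} we recall the ramification theory of conic bundles and define rulings, which generalize ruled multisections. In \S\ref{sparam} we show that a parametrization of small degree produces a small ruling. In \S\ref{sspec} we prove that rulings specialize, and in \S\ref{sislands} we study them on $Y\times\P^1$. The last two sections contain the main theorems. Very general conic bundles are treated in \S\ref{scliff} and the unirational examples in \S\ref{seven}.

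\section{Conic Bundles and Rulings}\label{sconic}

We begin by collecting the facts about Brauer classes that we need. A general reference is \cite{GS}.

A $2$-torsion Brauer class of a field has, at any discrete valuation $v$ with residue field $\kappa$, a {\it residue} in $\kappa^*/\kappa^{*2}$. It is {\it ramified} at $v$ if the residue is non-trivial. If $a$ is a unit, the residue of the quaternion class $(a,b)$ is $\bar a^{v(b)}$. In an extension of valued fields, the residue is restricted to the new residue field and raised to the power given by the ramification index.

Let $S$ be a smooth projective surface over $k$ with function field $F$, and let $\alpha\in\Br(F)[2]$. The {\it ramification curve} $\Delta\subset S$ is the reduced sum of the curves along which $\alpha$ is ramified. The residues define an irreducible double cover of each component of $\Delta$. We will use the following.
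\begin{enumerate}
\item The class $\alpha$ is that of a quaternion algebra \cite{dJ}, hence of a conic over $F$. A field extension splits $\alpha$ if and only if the conic has a point over it.
\item This conic is the generic fibre of a morphism $X\to S$, with $X$ smooth and projective, which has the following form outside a finite subset of $S$. It is a flat conic bundle with reduced discriminant $\Delta$, the fibres over $\Delta$ are pairs of distinct lines, and these lines are parametrized by the double covers above. One takes the Brauer-Severi variety of a maximal order \cite{AM,Sar,CI}. After blowing up $S$, one can choose $X$ to be {\it standard}, that is, a flat conic bundle over all of $S$ with relative Picard number one. Conversely, the discriminant of a standard conic bundle is the ramification curve of its class.
\item If $C$ is a smooth component of $\Delta$, then every branch point of its double cover lies on another component of $\Delta$. If $S=\P^2$, then $\alpha$ is determined by its residues \cite{AM}.
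\item The Brauer group of a regular local ring of dimension at most two injects into that of its fraction field. The image consists of the classes which are unramified at all height one primes \cite[\S7]{AG}.
\end{enumerate}

Now let $L$ be any field and consider a $2$-torsion class over $L(w)$. Its {\it ramification points} are the geometric points of $\P^1_L$ lying over closed points where it is ramified. Extending $L$ creates no new ramification points.

\begin{definition}
A {\it ruling of type $(e,r)$} for $\alpha$ is an extension $F\subset L(w)$ of fields over $k$, of degree at most $e$, such that $L$ is the function field of a curve over $k$ and $\alpha$ has at most $r$ ramification points on $\P^1_L$.
\end{definition}

A {\it multisection} of $X\to S$ is an irreducible surface in $X$ which dominates $S$, and its degree is its degree over $S$. It is {\it ruled} if it is birational to the product of a curve and $\P^1$. The function field of a multisection splits $\alpha$, so a ruled multisection of degree $e$ gives a ruling of type $(e,0)$. There is a converse.

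\begin{lemma}\label{lupper}
If $\alpha$ has a ruling of type $(e,r)$, then $X$ has a ruled multisection of degree at most $2^re$.
\end{lemma}
\begin{pf}
The residues define a two-to-one map of Galois sets onto the set of ramification points. It has at most $2^r$ sections, so one of them is defined over an extension $L'/L$ of degree at most $2^r$. Then $\alpha$ is unramified on $\P^1_{L'}$, so it comes from $\Br(L')$, which is zero by Tsen's theorem. The conic therefore has an $L'(w)$-point. The closure of its image in $X$ is a uniruled surface, hence a ruled one.
\end{pf}

If $S=\P^2$ and $\deg\Delta=n$, the lines through a point off $\Delta$ give a ruling of type $(1,n)$. So there is a ruled multisection of degree at most $2^n$.

\section{Unirational Parametrizations}\label{sparam}

In this section $k=\C$, and $X\to S$ and $\alpha$ are as in \S\ref{sconic}. We fix a dominant rational map $\P^3\dashrightarrow X$ of degree $\delta$ and construct from it a ruling whose type is bounded in terms of $\delta$.

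Let $F'$ be the algebraic closure of $F$ in $\C(\P^3)$ and put $e=[F':F]$. A conic is geometrically integral, so the compositum $F'\C(X)$ is the function field of the conic over $F'$ and has degree $e$ over $\C(X)$. Thus
$$\delta=em,\qquad m=[\C(\P^3):F'\C(X)].$$
For $\delta=1$, the next result is the irrationality statement in Sarkisov's theorem on $4K_S+\Delta$ \cite{Sar}.

\begin{proposition}\label{phodge}
There is a smooth projective surface $T$ with function field $F'$ such that the ramification curve $\Delta_T$ of $\alpha$ on $T$ has simple normal crossings and $K_T+\frac1{4m}\Delta_T$ is not pseudo-effective.
\end{proposition}
\begin{pf}
We first choose models. Replace $\P^3$ by $W\times\P^1$, where $W=\P^1\times\P^1$. For any smooth projective model $T$ of $F'$, the map $W\times\P^1\dashrightarrow T$ contracts only finitely many divisors to points. Each of these induces a divisorial valuation on $F'$. So after blowing up $T$ we may assume that no divisor is contracted to a point, and also that $\Delta_T$ has simple normal crossings. After permuting the three factors, we may assume that a general curve $\{\mathrm{pt}\}\times\P^1$ is not contracted.

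Let $X'\to T$ be a model of the conic over $F'$ as in fact 2 of \S\ref{sconic}. Let $Z\to W\times\P^1$ be a birational morphism from a smooth projective threefold on which the induced maps
$$h:Z\to X',\qquad g:Z\to T,\qquad q:Z\to W$$
are morphisms. Then $h$ has degree $m$, and the general fibre of $g$ is a smooth connected curve.

Let $M\subset Z$ be the preimage of a general very ample curve in $W$. It is nef, and it is irreducible by Bertini's theorem. The general fibres of $g$ and $q$ are different, so $M$ has degree $\mu>0$ on a general fibre of $g$. Hence $M$ and $h(M)$ are surfaces which dominate $T$. Put $D=h_*M$. Let $T^\circ\subset T$ be the complement of a finite set, chosen so that over $T^\circ$ the map $g$ is flat, $M$ and $D$ are finite, $\Delta_T$ is smooth and $X'$ has the form described in fact 2.

Let $\ell\simeq\P^1$ be a general fibre of $q$ and let $\gamma:\ell\to T$ be the restriction of $g$. We have $M\cdot\ell=0$ and $K_Z\cdot\ell=-2$. The image of $g^{-1}(T-T^\circ)$ in $W\times\P^1$ has codimension at least two, so $\gamma(\ell)\subset T^\circ$. Also $\ell$ meets $g^{-1}(\Delta_T)$ and the critical locus of $g$ only at general points of divisorial components, and transversally. These components map onto curves in $T$. So at each $b\in\ell$ there are analytic coordinates on $Z$ and $T$ in which
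\begin{equation}\label{elocal}
g(u_1,u_2,u_3)=(u_1^{a_b},u_2),
\end{equation}
with $u_1$ a parameter on $\ell$ if $a_b>1$. If $\gamma(b)\in\Delta_T$, then $a_b$ is the multiplicity of $b$ in $\gamma^*\Delta_T$. Put
$$A=\sum_{b\in\ell}(a_b-1),\qquad B=\{b\in\gamma^{-1}(\Delta_T)\mid a_b=1\}.$$
Since $a\leq 2(a-1)$ for $a\geq2$, we have
\begin{equation}\label{edelta}
\deg\gamma^*\Delta_T\leq |B|+2A.
\end{equation}

The surface $Z\times_T\ell$ is flat over $\ell$ with smooth connected general fibre, so it is integral. It has a tautological section $P$. Let $\lambda$ be a parameter on $\ell$ at $b$. In the coordinates (\ref{elocal}), the branch of $Z\times_T\ell$ containing $P$ is given by $u_1=u_1(\lambda)$, $u_2=u_2(\lambda)$. Hence the normalization is smooth along $P$, and the normal bundle of $P$ in it is the subbundle $\mathcal N\subset T_Z|_\ell$ spanned locally by $\partial/\partial u_3$. This is the kernel of $T_Z|_\ell\to\gamma^*T_T$, a map whose cokernel has length $A$. So on the minimal resolution $\Sigma$ of the normalization,
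\begin{equation}\label{eself}
P^2=\deg\mathcal N=2+\deg\gamma^*K_T+A.
\end{equation}

We now bound $P^2$ from above. The map $h$ induces a morphism $h_\ell:\Sigma\to X'\times_T\ell$ of degree $m$. For $b\in B$, the curve $\gamma$ is transverse to $\Delta_T$ at $b$. So the target of $h_\ell$ is smooth along its fibre over $b$, and this fibre consists of two $(-1)$-curves $\Lambda_b^+,\Lambda_b^-$ meeting once. The section $h_\ell(P)$ meets exactly one of them, say $\Lambda_b^+$. The divisors $V_b=h_\ell^*(\Lambda_b^+-\Lambda_b^-)$ are mutually orthogonal and satisfy
$$V_b^2=-4m,\qquad V_b\cdot P=1.$$

Let $M_\Sigma$ be the pullback of $M$ to $\Sigma$. Then $h_{\ell*}M_\Sigma$ is the pullback of $D$. Indeed, the two agree on the generic fibre over $\ell$, and neither has a vertical component because $M$ and $D$ are finite over $T^\circ$. The double cover of each component of $\Delta_T$ is irreducible, so $\Lambda_b^+$ and $\Lambda_b^-$ are algebraically equivalent in $X'$. Therefore
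$$M_\Sigma\cdot V_b=D\cdot\Lambda_b^+-D\cdot\Lambda_b^-=0.$$
We also have $M_\Sigma\cdot P=0$ and $M_\Sigma^2\geq0$. The class
$$P-\frac1\mu M_\Sigma+\frac1{4m}\sum_{b\in B}V_b$$
is orthogonal to a fibre of $\Sigma\to\ell$, so by the Hodge index theorem its square is not positive. Expanding the square gives $P^2+|B|/4m\leq0$. Together with (\ref{edelta}) and (\ref{eself}), this yields
$$\deg\gamma^*\Big(K_T+\frac1{4m}\Delta_T\Big)\leq P^2-2-A+\frac{|B|+2A}{4m}\leq-2.$$
The curves $\gamma(\ell)$ cover a dense subset of $T$, so the divisor is not pseudo-effective.
\end{pf}

To obtain a ruling we run a minimal model program. It is modelled on the one for orders in \cite{CImmp}, where the coefficient of the boundary is $\frac12$.

\begin{theorem}\label{truling}
If there is a dominant rational map $\P^3\dashrightarrow X$ of degree $\delta$, then there is a factorization $\delta=em$ such that $\alpha$ has a ruling of type $(e,12m-1)$.
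\end{theorem}
\begin{pf}
Take $T$ as in proposition~\ref{phodge} and put $\varepsilon=1/4m$. The pair $(T,\varepsilon\Delta_T)$ is klt, so its minimal model program ends with a Mori fibre space. We check by induction that each curve $C$ contracted by a birational step is a $(-1)$-curve. The surface then stays smooth, and the boundary remains $\varepsilon$ times the ramification curve.

We have $C^2<0$ and $(K_T+\varepsilon\Delta_T)\cdot C<0$, and we must show that $K_T\cdot C<0$. This is clear if $C\not\subset\Delta_T$. Otherwise $(K_T+C)\cdot C<(K_T+\varepsilon\Delta_T)\cdot C<0$, so $C\simeq\P^1$. Its double cover has at least two branch points, so fact 3 gives $(\Delta_T-C)\cdot C\geq2$, that is, $(K_T+\Delta_T)\cdot C\geq0$. Hence
$$(1-\varepsilon)K_T\cdot C=(K_T+\varepsilon\Delta_T)\cdot C-\varepsilon(K_T+\Delta_T)\cdot C<0.$$

The program therefore ends either with a $\P^1$-bundle over a curve whose fibres meet the ramification curve in degree less than $8m$, or with $\P^2$ and a ramification curve of degree less than $12m$. In the second case we use the pencil of lines through a general point. In both cases $F'=L(w)$ and $\alpha$ has fewer than $12m$ ramification points on $\P^1_L$.
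\end{pf}

\section{Specialization of Rulings}\label{sspec}

Ruledness is preserved under specialization, by a theorem of Matsusaka \cite{Mat} whose valuation-theoretic form is due to Ohm \cite{Ohm}. Chen and Stapleton \cite{CS} used this to bound the degrees of maps onto ruled varieties. We need a version for maps from ruled surfaces which also keeps track of ramification points.

For a field $\kappa$ we write $\kappa\{\tau\}=\bigcup_N\kappa((\tau^{1/N}))$ for the field of Puiseux series. Its finite extensions are the fields $\kappa'\{\tau\}$ with $\kappa'/\kappa$ finite, of the same degree. A non-zero Puiseux series is a square if and only if its leading coefficient is.

\begin{proposition}\label{pspec}
Let $k_0$ be algebraically closed and let $F$ be the function field of a surface over $k_0\{\tau\}$. Let $v$ be a valuation of $F$ extending the $\tau$-adic one, whose residue field $F_0$ is the function field of a surface over $k_0$. Let $\alpha\in\Br(F)$ and $\alpha_0\in\Br(F_0)$ be the images of a class in $\Br(\O_v)[2]$. If $\alpha$ has a ruling of type $(e,r)$, then so does $\alpha_0$.
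\end{proposition}
\begin{pf}
Let $F\subset L(w)$ be the ruling and extend $v$ to $L(w)$. The new residue field $\kappa$ has degree at most $e$ over $F_0$. We show that it gives the required ruling.

We first pass to a discrete valuation. Put $\varpi=\tau^{1/N}$. For $N$ sufficiently divisible, $L$ is obtained by base change from the function field $L_N$ of a curve over $k_0((\varpi))$, and $L_N(w)$ has residue field $\kappa$. We may also assume that $\alpha$ comes from an Azumaya algebra over the valuation ring of $L_N(w)$ and has at most $r$ ramification points on $\P^1_{L_N}$. Choose two elements of $L_N(w)$ with algebraically independent residues. They generate over $k_0((\varpi))$ a subfield on which $v$ is the Gauss valuation, and $L_N(w)$ is finite over this subfield. So $v$ is discrete on $L_N(w)$. By Abhyankar's lemma we may enlarge $N$ so that $\varpi$ is a uniformizer.

Let $\widehat F$ be the completion of $L_N(w)$. The residue field of $L_N$ has transcendence degree at most one over $k_0$. Let $L_0$ be its algebraic closure in the finitely generated field $\kappa$. By Hensel's lemma, $\widehat F$ contains a finite unramified extension $L'$ of the completion of $L_N$ with residue field $L_0$. Let $R$ be the valuation ring of $L'$.

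Replacing $w$ by $1/w$ if necessary, assume $v(w)\geq0$. If the residue of $w$ lies in $L_0$, lift it to $a\in R$, replace $w$ by $(w-a)/\varpi$ and repeat. If this never stopped, then $w$ would lie in the complete ring $R$. We would have $L_N(w)\subset L'$ and so $\kappa=L_0$, which is impossible since $\kappa$ has transcendence degree two. So after a change of coordinate over $L'$, the residue $w_0$ of $w$ is transcendental over $L_0$. Then $v$ is the Gauss valuation on $L'(w)$. This field is dense in $\widehat F$, so $\kappa=L_0(w_0)$.

On the regular surface $\P^1_R$, the class $\alpha$ is unramified along the closed fibre. Its ramification locus is thus a horizontal divisor of degree at most $r$, which meets the closed fibre in at most $r$ geometric points. At any other closed point, $\alpha$ extends to the local ring by fact 4, so $\alpha_0$ is unramified there.
\end{pf}

\section{Islands}\label{sislands}

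The islands theorem of Ahlfors says that a non-constant meromorphic function on the plane has a univalent inverse branch over one of any five discs with disjoint closures. Benedetto \cite{Ben} proved a non-archimedean version with four discs. We only need it for rational functions, but we must control the field of definition of the branch, so we give a proof.

Let $\kappa$ be a field. For $j=1,2,3,4$, let $U_j\subset\bar\kappa\{\sigma\}$ be the disc of series $z$ such that $z-j$ has positive order.

\begin{definition}
Let $f\in\kappa\{\sigma\}(w)$ be non-constant and let $\kappa\subset\kappa_s\subset\bar\kappa$. An {\it island of $f$ defined over $\kappa_s$} is a map $s:U_j\to\P^1(\bar\kappa\{\sigma\})$, for some $j$, such that
\begin{enumerate}
\item $f(s(z))=z$ and $f$ is unramified at $s(z)$ for all $z\in U_j$;
\item if $\kappa_s\subset\kappa'\subset\bar\kappa$ and $z\in U_j\cap\kappa'\{\sigma\}$, then $s(z)$ is rational over $\kappa'\{\sigma\}$.
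\end{enumerate}
\end{definition}

\begin{lemma}\label{lislands}
If $f$ has degree $d\geq1$, then it has four islands with disjoint images, each defined over an extension of $\kappa$ of degree at most $d$.
\end{lemma}
\begin{pf}
Let $R=\kappa[[\sigma^{1/N}]]$, where $f$ is defined over the fraction field of $R$. Let $\mathcal C\to\P^1_R$ be the normalization in the extension of function fields given by $f$. It is finite of degree $d$, and it is flat because normal surfaces are Cohen-Macaulay. By Abhyankar's lemma we may choose $N$ so that it is \'etale over the generic point of the closed fibre. Its discriminant divisor is then horizontal, and has degree $2d-2$ by the Riemann-Hurwitz formula. Restrict this divisor to the closed fibre and let $m_j$ be its multiplicity at the point $j$.

The fibre of $\mathcal C$ over this point has length $d$. If it has $n_j$ geometric points, then its trace form has corank $d-n_j$, so $d-n_j\leq m_j$. At least $2n_j-d\geq d-2m_j$ of these points are reduced. Hence the four fibres together contain at least $4d-2(2d-2)=4$ reduced $\bar\kappa$-points.

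At such a point $\mathcal C\to\P^1_R$ is \'etale, and the field of definition $\kappa_s$ of the point has degree at most $d$ over $\kappa$. An element $z\in U_j\cap\kappa'\{\sigma\}$ with $\kappa'\supset\kappa_s$ is a point of $\P^1_R$ with values in some ring $\kappa'[[\sigma^{1/N'}]]$. By Hensel's lemma it has a unique lift $s(z)$ to $\mathcal C$ which reduces to the given point. This defines an island, and different points give disjoint images.
\end{pf}

For the rest of the paper we fix the notation
$$k_0=\C\{\sigma\},\qquad k=k_0\{\tau\},\qquad F=k(x,y),\qquad t=\frac1\tau\Big(x^2-1-\frac{y^2}x\Big).$$
The field $k$ is algebraically closed with the cardinality of $\C$, so it is isomorphic to $\C$. Let $Y$ be the elliptic curve $y^2=x^3-x$ and let $K=\C(Y)$. We take the discs $U_j$ in $\bar K\{\sigma\}$. The next result says that on one of these discs, a ruling removes no more ramification than a constant field extension of the same degree.

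\begin{proposition}\label{pkey}
Let $\beta\in\Br(k_0(x,t))[2]$ and suppose that its image in $\Br(F)$ has a ruling of type $(e,r)$. Then there are an index $j$ and an extension $K'/K$ of degree at most $e$ such that, on the $t$-line over $K'\{\sigma\}$, the class $\beta$ has at most $r/4$ ramification points in $U_j$.
\end{proposition}
\begin{pf}
The field $F$ is the quadratic extension of $k(x,t)$ given by
$$y^2=x^3-x-\tau xt.$$
Extend the $\tau$-adic Gauss valuation of $k(x,t)$ to $F$. The residue field is $k_0(Y)(t)$, and the valuation ring contains $k_0(x,t)$. So by proposition~\ref{pspec}, the class $\beta$ has a ruling $k_0(Y)(t)\subset L(w)$ of type $(e,r)$.

Every rational map $\P^1_L\dashrightarrow Y_L$ is constant, so $k_0(Y)\subset L$. Thus $t=f(w)$ for a rational function $f$ over $L$ whose degree $d\geq1$ satisfies $d\,[L:k_0(Y)]\leq e$. The inclusion $k_0(Y)\subset K\{\sigma\}$ extends to an inclusion $L\subset\kappa\{\sigma\}$ with $[\kappa:K]\leq[L:k_0(Y)]$. By lemma~\ref{lislands}, there are four islands $s$ of $f$ with disjoint images, defined over fields $\kappa_s$ with $[\kappa_s:K]\leq e$. The image of one of them, say $s:U_j\to\P^1(\bar K\{\sigma\})$, contains at most $r/4$ of the ramification points of the ruling. Put $K'=\kappa_s$.

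Let $z\in U_j$ be a ramification point of $\beta$ over $K'\{\sigma\}$, with field of definition $\kappa'\{\sigma\}$. Then $s(z)$ is rational over $\kappa'\{\sigma\}$ and $f$ is unramified there. Over this field, the residue of $f^*\beta$ at $s(z)$ therefore equals the residue of $\beta$ at $z$, which is non-trivial. So $s(z)$ is a ramification point of the ruling. As $s$ is injective, the result follows.
\end{pf}

\section{Even Clifford Algebras of Plane Curves}\label{scliff}

We now apply proposition~\ref{pkey} to very general conic bundles. Following \cite[\S9]{CI}, the first step is to write their Brauer classes as even Clifford algebras.

Let $Q$ be a non-degenerate quadratic form over a field containing $\sqrt{-1}$. We write $c(Q)$ for the Brauer class of the even Clifford algebra $Cl_0(Q)$ if the rank is odd, and of $Cl_0(Q\perp\langle1\rangle)$ if it is even. Since $-1$ is a square, this agrees with the Hasse invariant \cite[V.3]{Lam}:
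\begin{equation}\label{ehasse}
c\langle a_1,\ldots,a_N\rangle=\sum_{i<j}(a_i,a_j).
\end{equation}

Let $n=d_1+\cdots+d_N$, where the $d_i$ are positive and have the parity of $n$. A {\it matrix of type $(d_1,\ldots,d_N)$} is a symmetric matrix $Q$ whose entries $Q_{ij}$ are polynomials in $x,y$ of degree at most $(d_i+d_j)/2$. It is {\it generic} if the coefficients of the $Q_{ij}$ with $i\leq j$ are algebraically independent over $\Q$. If $\det Q\neq0$, then homogenizing gives an exact sequence on $\P^2$
$$0\to\bigoplus_i\O\Big(-\frac{n+d_i}2\Big)\stackrel{Q}{\longrightarrow}\bigoplus_i\O\Big(-\frac{n-d_i}2\Big)\to\eta_Q\to0.$$
Let $\Delta_Q$ be the curve of degree $n$ defined by the determinant. When it is smooth, $\eta_Q$ is a line bundle on it with trivial square.

Consider the variety of pairs $(\Delta,\eta)$, where $\Delta$ is a smooth plane curve of degree $n\geq4$ and $\eta$ is a line bundle of order two on $\Delta$. We use the following description of it \cite[\S4]{Bea}. For $n$ even it is irreducible, and its general point is $(\Delta_Q,\eta_Q)$ with $Q$ of type $(2,\ldots,2)$. For $n$ odd it has two components, whose general points arise in the same way from the types $(1,\ldots,1)$ and $(1,\ldots,1,3)$.

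\begin{lemma}\label{lcliff}
Let $X\to\P^2$ be a standard conic bundle with very general discriminant of degree $n\geq4$. Then its Brauer class is $c(Q)$ for a generic matrix $Q$ of one of these three types.
\end{lemma}
\begin{pf}
The ramification data of $X$ is a pair $(\Delta,\eta)$ as above. The variety of pairs is finite over the space of smooth curves, so $(\Delta,\eta)$ is a generic point over $\bar\Q$ of one of its components. This component is dominated by the space of matrices of one of the three types. Hence $(\Delta,\eta)=(\Delta_Q,\eta_Q)$ with $Q$ generic. By fact 3, it remains to compute the residues of $c(Q)$.

Changing the affine chart replaces $Q$ by an isometric form if $n$ is even, and by a similar form of odd rank if $n$ is odd. Neither changes $c(Q)$. The even Clifford algebra of a form of odd rank is Azumaya where the form is non-degenerate \cite[\S3]{CI}, so $c(Q)$ is unramified off $\Delta$.

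Along $\Delta$, the adjugate of $Q$ has rank one and induces the isomorphism $\eta^{\otimes2}\simeq\O_\Delta$. Its entries are thus the products $s_is_j$ of the generating sections $s_i\in H^0(\eta(\frac{n-d_i}2))$. Choose $i$ with $s_i\neq0$ and let $Q'$ be obtained by deleting the $i$-th row and column. Then $Q'$ is unimodular at the generic point of $\Delta$, and $Q\simeq Q'\perp\langle\det Q/\det Q'\rangle$. By (\ref{ehasse}) the residue is the restriction of $\det Q'$. This is the square of a rational section of $\eta$, namely the dehomogenization of $s_i$, so it defines the double cover attached to $\eta$.
\end{pf}

The advantage of this description is that $Q$ can be specialized at will.

\begin{lemma}\label{lanyQ}
Let $Q$ be a generic complex matrix and let $Q_0$ be a matrix of the same type over $k$ with $\det Q_0\neq0$. If $c(Q)$ has a ruling of type $(e,r)$, then so does $c(Q_0)$.
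\end{lemma}
\begin{pf}
Choose a matrix $Q_1$ of the same type over $k$ whose coefficients are algebraically independent over the field generated by those of $Q_0$. Then $Q_0+uQ_1$ is a generic matrix over $k\{u\}$. The given ruling is defined over a countable algebraically closed subfield of $\C$ containing the coefficients of $Q$. We can embed this subfield in $k\{u\}$ so that $Q$ goes to $Q_0+uQ_1$. Hence $c(Q_0+uQ_1)$ has a ruling of type $(e,r)$.

The form $Q_0+uQ_1$ is unimodular over the ring of the Gauss valuation of $k\{u\}(x,y)$. So the even Clifford algebra defining $c(Q_0+uQ_1)$ is Azumaya over this ring, and its reduction has class $c(Q_0)$. Now apply proposition~\ref{pspec}.
\end{pf}

\begin{theorem}\label{tgeneral}
Let $X\to\P^2$ be a standard conic bundle with very general discriminant of degree $n$, and put $\rho=\lfloor n/16\rfloor$.
\begin{enumerate}
\item Every ruled multisection of $X$, and in particular every rational one, has degree at least $2^{\rho-1}$.
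\item Every dominant rational map $\P^3\dashrightarrow X$ has degree at least $\rho/3$.
\end{enumerate}
\end{theorem}
\begin{pf}
We may assume $\rho\geq1$. We claim that if the class of $X$ has a ruling of type $(e,r)$, then
\begin{equation}\label{emain}
\frac r4+\log_2e\geq\rho-1.
\end{equation}
Part 1 is the case $r=0$. For part 2, consider a map of degree $\delta$ and write $\delta=em$ as in theorem~\ref{truling}. Then $\rho-1<3m+\log_2e\leq3em=3\delta$, so $\rho\leq3\delta$.

To prove (\ref{emain}), write the class of $X$ as $c(Q)$ using lemma~\ref{lcliff}. Choose $\lambda_1,\ldots,\lambda_\rho\in\C[x]$ of degree one such that the differences $\lambda_b-\lambda_{b'}$, for $b<b'$, have degree one and have distinct roots, all different from $0,\pm1$. Put
$$t_{jb}=j+\sigma\lambda_b,\qquad 1\leq j\leq4,\quad1\leq b\leq\rho.$$
Let $Q_0$ be the block diagonal matrix of the same size as $Q$ which consists of the $4\rho$ blocks
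$$\begin{pmatrix}x^2-1-\tau t_{jb}&y\\ y&x\end{pmatrix}\ \ (n\text{ even}),\qquad
\begin{pmatrix}-1-\tau t_{jb}&y&x\\ y&x&0\\ x&0&-1\end{pmatrix}\ \ (n\text{ odd}),$$
followed by an identity matrix. We have $8\rho\leq n/2$ and $12\rho\leq n-3$, so the blocks fit and $Q_0$ has the same type as $Q$.

Over $F$, these blocks diagonalize to $\langle\tau(t-t_{jb}),x\rangle$ and $\langle\tau(t-t_{jb}),x,-1\rangle$ respectively. Now $\tau$ and $-1$ are squares, and $\langle x,x\rangle\simeq\langle1,1\rangle$. So $c(Q_0)$ is the image of
$$\beta=c\,\langle t-t_{11},\ldots,t-t_{4\rho}\rangle\in\Br(k_0(x,t)).$$
By lemma~\ref{lanyQ} we may apply proposition~\ref{pkey} to $\beta$. Let $j$ and $K'$ be as given there.

By (\ref{ehasse}), the residue of $\beta$ at $t_{jb}\in U_j$ is the product of the differences $t_{jb}-t_{j'b'}$ over all $(j',b')\neq(j,b)$. The factors with $j'\neq j$ have leading coefficient in $\C^*$, so they are squares in $K\{\sigma\}$. The residue is therefore the class of
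$$c_b=\prod_{b'\neq b}(\lambda_b-\lambda_{b'}).$$
The elements $c_1,\ldots,c_{\rho-1}$ are independent in $K^*/K^{*2}$. Indeed, at a point of $Y$ over the root of $\lambda_b-\lambda_\rho$, the function $c_b$ has a simple zero and the others in the list are units. By Kummer theory, at most $\log_2e$ of them become squares in $K'$. So over $K'\{\sigma\}$, the class $\beta$ has at least $\rho-1-\log_2e$ ramification points in $U_j$. This proves (\ref{emain}).
\end{pf}

\textbf{Remark:} In particular, $X$ has no unirational parametrization of degree two once $n\geq112$. In that range this answers the question raised after Theorem 1.1 of \cite{DJR}. We have not tried to optimize the constants.

\section{Conic Bundles with Prescribed Degree of Unirationality}\label{seven}

The threefolds of theorem~\ref{tgeneral} may well fail to be unirational when $n$ is large. In this section we build a rational multisection into the Brauer class, and use proposition~\ref{pkey} to show that the resulting parametrization has the least possible degree.

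Fix an even integer $e\geq2$ and a general polynomial $p\in\C[w]$ of degree $e$. Let $E=\C(x)$ and let $\widetilde E\subset\bar K$ be the splitting field of $p(w)-x$. Its Galois group is the symmetric group $\mathfrak S_e$ on the roots. The quadratic extension $K/E$ is ramified at $x=0$ and $\widetilde E/E$ is not, so we also have $\Gal(K\widetilde E/K)=\mathfrak S_e$.

By a {\it bisection} we mean an unordered partition of the roots into two halves of size $e/2$. The bisections and the halves form transitive $\mathfrak S_e$-sets, which correspond to fields $E_1\subset E_1(\sqrt c)$ for some $c\in E_1^*$. The $E$-embeddings $\iota:E_1\to\bar K$ correspond to the bisections. Galois theory gives the following for any field $E\subset E'\subset\bar K$.
\begin{equation}\label{eswap}
\parbox{0.82\textwidth}{The element $\iota(c)$ is a non-square in $E'\iota(E_1)$ if and only if some element of $\Gal(E'\widetilde E/E')$ interchanges the two halves of the bisection $\iota$.}
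\end{equation}

\begin{lemma}\label{lgroup}
A subgroup $H\subset\mathfrak S_e$ of index less than $e$ contains an element which interchanges the halves of some bisection.
\end{lemma}
\begin{pf}
If $e=2$ then $H=\mathfrak S_2$. If $e=4$ then $H$ contains the normal Klein four-group, and if $e\geq6$ it contains the alternating group. So $H$ contains an element of cycle type $(2)$ or $(2,e-2)$. All its cycles have even length, and we get a suitable half by taking every second root in each cycle.
\end{pf}

Choose a primitive element $\theta$ of $E_1/E$ and define
$$\beta=\sum_{j=1}^4\sum_{b=1}^{3e}\cores\big(c,\ t-j-\sigma(\theta+b)\big)\in\Br(k_0(x,t))[2],$$
where the corestriction is from $E_1\otimes_Ek_0(x,t)$. Let $\alpha$ be the image of $\beta$ in $\Br(F)$. By facts 1 and 2, it is the class of a standard conic bundle $X_e$ over a blowup of $\P^2_k$. We view $X_e$ as a complex threefold by means of an isomorphism $k\simeq\C$.

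\begin{theorem}\label{teven}
For every even $e\geq2$, the smooth projective threefold $X_e$ is unirational and its degree of unirationality is exactly $e$.
\end{theorem}
\begin{pf}
Let $w$ be a root of $p(w)=x$. A permutation which fixes a root cannot interchange the halves of a bisection. So by (\ref{eswap}), $c$ is a square in $E_1\otimes_E\C(w)$. Corestriction commutes with base change, so $\alpha$ is split by the field $k(w,y)$, which has degree $e$ over $F$. The conic becomes $\P^1$ over this field. Hence $k(X_e)$ has a purely transcendental extension field of degree $e$, that is, there is a dominant rational map $\P^3\dashrightarrow X_e$ of degree $e$.

Suppose there is such a map of degree $\delta<e$. By theorem~\ref{truling}, $\alpha$ has a ruling of type $(\delta,12\delta-1)$. Proposition~\ref{pkey} then gives an index $j$ and an extension $K'/K$ of degree less than $e$ such that, over $K'\{\sigma\}$, the class $\beta$ has fewer than $3e$ ramification points in $U_j$.

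The group $\Gal(K'\widetilde E/K')$ has index less than $e$ in $\mathfrak S_e$. By lemma~\ref{lgroup} and (\ref{eswap}), there is an embedding $\iota$ such that $\iota(c)$ is not a square in $K''=K'(\iota(\theta))$. Consider the $3e$ points
$$z_b=j+\sigma(\iota(\theta)+b)\in U_j,\qquad1\leq b\leq3e.$$
Each has field of definition $K''\{\sigma\}$ over $K'\{\sigma\}$. Distinct conjugates of $\theta$ have the same trace, so they cannot differ by an integer. Hence the points $j'+\sigma(\iota'(\theta)+b')$ are distinct for distinct triples $(j',\iota',b')$.

Over $K''\{\sigma\}$, the corestriction indexed by $(j,b)$ is the sum of $(\iota(c),t-z_b)$ and of terms coming from the other embeddings. By what we just saw, this is the only term in $\beta$ which can be ramified at $z_b$. So the residue of $\beta$ at $z_b$ is the non-trivial class $\iota(c)$. Thus $\beta$ has at least $3e$ ramification points in $U_j$, a contradiction.
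\end{pf}

\textbf{Remark:} Applied to a ruling of type $(e-1,0)$, the same argument shows that $X_e$ has no ruled multisection of degree less than $e$. We do not know which odd integers are degrees of unirationality of threefolds, or whether the bound in part 2 of theorem~\ref{tgeneral} can be made exponential.

\medskip
The table below summarizes the last two sections, with $\rho=\lfloor n/16\rfloor$.

\begin{center}
\begin{tabular}{c|c|c}
conic bundle & least degree of a & degree of\\
 & ruled multisection & unirationality\\
\hline
very general, $\deg\Delta=n$ & between $2^{\rho-1}$ and $2^n$ & at least $\rho/3$, possibly $\infty$\\
$X_e$, $e$ even & $e$ & $e$
\end{tabular}
\end{center}

\end{document}
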